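\documentclass{amsart}
\usepackage[hmargin=2.5cm,top=1.5cm,bottom=1.5cm,includehead]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\f}{\frac}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\sm}{\mathsf m}
\newcommand{\se}{\mathsf e}
\newcommand{\sY}{\mathsf Y}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\est}[1]{\smallskip\noindent$\bullet$ \underline{\emph{#1}.}}

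\begin{document}

\title[The Zakharov-Karpman damping law]{Particle trapping and weak collisions: the Zakharov-Karpman damping law for the Vlasov-Poisson-Fokker-Planck system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how Langmuir waves decay in the one-dimensional Vlasov-Poisson-Fokker-Planck system when they are strong enough to trap particles. Let $k\ll1$ be the fundamental wave number, $\gamma$ its Landau rate and $\nu$ the collision frequency, with $\gamma^{3-\delta}\le\nu\le\gamma^{1+\delta}$. For all data of sufficiently small free energy, with no regularity assumption, the field consists of two waves. Uniformly in time, their amplitudes follow the equation $\dot a=-\gamma G(\omega_B^3/\nu k^2)a$, where $\omega_B$ is the bounce frequency and $G$ is a universal function. The argument of $G$ may be exponentially small or exponentially large in $k^{-2}$. The first case gives Landau's exponential decay. The second gives the law predicted by Zakharov and Karpman in 1963, with its exact constant, and the amplitude behaves like $(1-t/T_*)_+^{2/3}$.
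\end{abstract}

\maketitle

\section{Introduction}

Consider electrons moving against a uniform background on a circle whose length is $2\pi/k$ Debye lengths, with collision frequency $\nu$. After the position is rescaled to $\T=\R/2\pi\mathbb Z$, their distribution $F\ge0$ solves
\begin{equation}\label{VPF}
\left\{\begin{aligned}
&\pa_tF+kv\pa_xF+E\pa_vF=\nu\pa_v(\pa_vF+vF),\qquad (x,v)\in\T\times\R,\\
&k\pa_xE=\int_\R F\,dv-1,\qquad \int_\T E\,dx=0.
\end{aligned}\right.
\end{equation}
Throughout, the measure on $\T$ is normalized to have mass one, and $\iint F\,dxdv=1$. The equilibrium is $\mu(v)=(2\pi)^{-1/2}e^{-v^2/2}$. The free energy and the Fisher information are
\[
\cH(t)=\iint F\log\f F\mu\,dxdv+\f12\int E^2dx,\qquad I(t)=\iint\big|2\pa_v\sqrt F+v\sqrt F\big|^2dxdv .
\]
By a \emph{solution} we mean a distributional solution on $[0,\infty)$, weakly continuous in $L^1$, which satisfies
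\begin{equation}\label{dee}
\cH(t)+\nu\int_0^tI(t')\,dt'\le\cH(0)<\infty\qquad\text{for all }t\ge0 .
\end{equation}
Smooth, rapidly decaying data give global classical solutions, and these satisfy \eqref{dee} with equality. (See \cite{De}; in the periodic case $E$ is bounded a priori.) No other information on $F$ will be used.

\subsection{Background and related work}
Landau \cite{La} found that small plasma waves decay exponentially without collisions. A wave of finite amplitude behaves differently. It traps the resonant particles, which oscillate in its troughs at the bounce frequency $\omega_B$ and flatten the distribution there. O'Neil \cite{ON} argued that this stops the damping. Weak collisions keep rebuilding the slope of the distribution, so the decay continues at a reduced rate. Zakharov and Karpman \cite{ZK} computed this rate formally for a Fokker-Planck model and found it proportional to the amplitude raised to the power $-\f32$. Their law is the classical physical answer to the question of how weak collisions affect nonlinear Landau damping. The steady resonant layer behind it was studied further in \cite{Au,BB}, and the same layer equation occurs for shear flows \cite{Ha}. Formal reductions to a single wave are given in \cite{CJ}. The range of validity of the law is not obvious: recent simulations \cite{JT} find a weaker dependence on the amplitude in their range of parameters.

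The mathematical theory has concentrated on data for which the linear picture survives. Without collisions, nonlinear Landau damping was proved by Mouhot and Villani \cite{MV} and extended to Gevrey-3 regularity in \cite{BMM,IPWW}. With weak collisions, Bedrossian \cite{Bj} and Chaturvedi, Luk and Nguyen \cite{CLN} treated Sobolev data of size $\nu^{1/3}$. Luo \cite{L1}, whose paper is our starting point, and Bedrossian, Zhao and Zi \cite{BZZ} reached the size $\nu^{\f{1-3s}{3-3s}}$ in Gevrey-$\f1s$ classes with $s<\f13$, and a size independent of $\nu$ for smoother data. The Landau operator is treated in \cite{BZZ2}. Zhao and Zi \cite{ZZ1} identified the threshold $\nu^{1/2}$ at low regularity. Above the smooth thresholds, solutions with large echo growth are studied in \cite{L2,ZZ2}.

These results are set on a fixed torus. They either show that the nonlinearity is a perturbation or construct special solutions for which it is not. To our knowledge, none describes the decay when trapping changes the rate at leading order, and the Zakharov-Karpman law has not been derived rigorously. We derive it here, together with the whole transition to Landau's law. As in the physical theory, we take $k$ small, so that the Langmuir waves are weakly damped.

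\subsection{Notations}
We write $g_n=\int_\T ge^{-inx}dx$ for Fourier coefficients. The mean over $\T$ is $\av g$, and $g_{\neq}=g-\av g$. The inner product of $L^2(\T\times\R)$ is $(\cdot,\cdot)$ and its norm is $\|\cdot\|$. We fix a smooth even function $\chi$ with $\mathbf 1_{[-1,1]}\le\chi\le\mathbf 1_{[-2,2]}$.

Two small parameters, $\gamma$ and $\kappa$, are introduced below. We write $X\la Y$, or $X=\cO(Y)$, if $|X|\le\gamma^{-C\kappa}Y$ for an absolute constant $C$ and all $k\le k_0(\delta,\kappa)$. Since $\log\f1\gamma\sim\f1{2k^2}$, this notation absorbs constants, powers of $k^{-1}$ and factors $e^{C/k}$. For functions of $t\ge0$ we set
\[
\|g\|_*^2=\gamma\int_0^\infty e^{-2\gamma t}|g(t)|^2dt,\qquad \wh g(\zeta)=\int_0^\infty e^{i\zeta t}g(t)\,dt .
\]
Then $\|g\|_*^2=\f\gamma{2\pi}\int_\R|\wh g(\xi+i\gamma)|^2d\xi$ and $\gamma\int_0^{1/\gamma}|g|\,dt\le C\|g\|_*$.

\subsection{Reformulation of the problem}
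Set $f=F-\mu$ and $J=\pa_vF+vF=\pa_vf+vf$. The Fourier modes of $f$ satisfy
\begin{equation}\label{mode}
\pa_tf_n+iknvf_n+E_n\mu'=\nu\pa_vJ_n-(E\pa_vf)_n=\pa_vR_n,\qquad iknE_n=\int f_n\,dv,\qquad R:=\nu J-Ef .
\end{equation}
For $n\ge1$ the dispersion function is
\[
D_n(\zeta)=1+\f1{kn}\int\f{\mu'(v)}{\zeta-knv}\,dv,\qquad \Im\zeta>0,
\]
extended continuously to the real axis. For small $k$ and $n=1,2$, the function $\Re D_n$ has a simple real zero $\omega_n=1+O(k^2)$. The frequency, phase velocity and Landau rate of the fundamental wave are
\[
\omega=\omega_1,\qquad c=\f\omega k,\qquad \gamma=\f{\pi|\mu'(c)|}{\beta k^2}=\sqrt{\f\pi8}\,k^{-3}e^{-\f1{2k^2}-\f32}\big(1+O(k^2)\big),
\]
where $\beta=\Re D_1'(\omega)=2+O(k^2)$. We measure the waves moving to the right and to the left by
\begin{equation}\label{Apm}
A_\pm(t)=\f1{ik\beta}\int\varphi(\pm v)f_1(t,v)\,dv,\qquad \varphi(v)=\f{1-\chi(v-c)}{\omega-kv}.
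\end{equation}
The symmetry $(x,v)\mapsto(-x,-v)$ of \eqref{VPF} replaces $A_\pm$ by $-\overline{A_\mp}$.

A wave $2\Re(Ae^{ix})$ with $|A|=a$ has bounce frequency $\omega_B=(2ka)^{1/2}$. Trapping is compared with collisions through the parameter
\[
\Omega(a)=\f{\omega_B^3}{\nu k^2}=\f{(2ka)^{3/2}}{\nu k^2}.
\]
Let $X$ be the space of smooth real functions $u(y,p)$ on $\T\times\R$ with $\nabla u\in H^\infty$ and $\av u(0)=0$. We show in Section \ref{S3} that for each $\lambda>0$ the equation
\begin{equation}\label{layer}
\big(p\pa_y-\sin y\,\pa_p+\lambda\pa_p^2\big)r^\lambda=\sin y
\end{equation}
has a unique solution in $X$. We define
\begin{equation}\label{defG}
G(\Omega)=\f2{\pi\Omega}\big\|\pa_pr^{1/\Omega}\big\|^2\quad(\Omega>0),\qquad G(0)=1 .
\end{equation}

\subsection{Main results}
\begin{thm}\label{T1}
For every $\delta\in(0,1)$ there exist $\kappa>0$ and $k_0>0$ with the following property. Assume that
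\begin{equation}\label{range}
k\le k_0,\qquad \gamma^{3-\delta}\le\nu\le\gamma^{1+\delta},\qquad \gamma^{\kappa}\nu^{\f23}\le\eps\le\gamma^{-\kappa}\nu^{\f23},
\end{equation}
and let $F$ be any solution of \eqref{VPF} with $\cH(0)\le\eps^2$.
\begin{itemize}
\item[(1)] The field consists of two waves: for every $t\ge0$,
\[
\gamma\int_t^{t+1/\gamma}\big\|E-2\Re\big((A_++A_-)e^{ix}\big)\big\|_{L^2_x}^2dt'\le\gamma^{\f12}\eps^2 .
\]
\item[(2)] Let $a_\pm$ be the solutions of
\begin{equation}\label{ODE}
\f{da}{dt}=-\gamma\,G\big(\Omega(a)\big)\,a,\qquad a_\pm(0)=|A_\pm(0)| .
\end{equation}
Then
\[
\sup_{t\ge0}\big||A_\pm(t)|-a_\pm(t)\big|\le\gamma^\kappa\eps .
\]
\end{itemize}
\end{thm}

\begin{thm}\label{T2}
The function $G$ is positive and continuous on $[0,\infty)$, and $\Omega G(\Omega)$ is nondecreasing. With $\Pi(\se)=\int_\T\sqrt{2(\se+\cos y)}\,dy$,
\[
\lim_{\Omega\to\infty}\Omega G(\Omega)=C_*:=\f4\pi\lim_{L\to\infty}\Big(\Pi(L)-\int_1^L\f{d\se}{\Pi(\se)}\Big).
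\]
\end{thm}

Numerically, $C_*\approx1.756$. The two classical laws are the two ends of \eqref{ODE}.

\begin{cor}\label{C1}
Consider a family of solutions as in Theorem \ref{T1}, with $\delta$ fixed and $k\to0$. Set $a_0=|A_+(0)|$ and $\Omega_0=\Omega(a_0)$, and assume that $\eps/a_0$ stays bounded. Then the following hold uniformly in $t\ge0$.
\begin{itemize}
\item[(1)] (Landau) If $\Omega_0\to0$, then $|A_+(t)|=a_0\big(e^{-\gamma t}+o(1)\big)$.
\item[(2)] (Zakharov-Karpman) If $\Omega_0\to\infty$, then
\[
|A_+(t)|=a_0\Big(\Big(1-\f t{T_*}\Big)_+^{\f23}+o(1)\Big),\qquad T_*=\f{2\Omega_0}{3C_*\gamma}.
\]
\end{itemize}
The same statements hold for $A_-$.
\end{cor}

\begin{rmk}
The standard datum $F(0)=(1+\alpha\cos x)\mu$ is covered with $\eps=\alpha/k$. For it, $|A_\pm(0)|\sim\f\alpha{4k}$ and $\Omega_0\sim(\alpha/2)^{3/2}/(\nu k^2)$. Condition \eqref{range} allows every $\Omega_0$ between $\gamma^\kappa$ and $\gamma^{-\kappa}$. In case \emph{(2)} the wave can therefore outlive the Landau time $\gamma^{-1}$ by a factor exponentially large in $k^{-2}$. In particular, on a long torus Landau's law fails for analytic data at the amplitude $\nu^{2/3}$. This does not contradict the thresholds recalled above, whose constants depend on the torus. Multiplying by Maxwellians in the other velocity variables gives planar solutions in any dimension.
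\end{rmk}

\begin{rmk}
The exponent $\kappa$ is a small multiple of $\delta$, and we have not optimized it. We do not treat waves whose amplitude stays fixed as $\nu\to0$, non-planar perturbations or the Landau collision operator. Nor do we track the phase of the waves.
\end{rmk}

\subsection{Heuristic}
This subsection is not used in the proofs. Set $w=(\nu k^2)^{1/3}$. The wave exchanges energy with the particles for which $|kv-\omega|\lesssim\max\{w,\omega_B\}$. If these particles adjust quickly to the current amplitude, their perturbed distribution solves \eqref{layer}, up to scaling and a reflection.

For $\Omega\ll1$, a particle diffuses out of the resonance before it completes a bounce, and Landau's computation applies. For $\Omega\gg1$, the distribution is flat across an island of width $\omega_B/k$. The wave must replace the momentum that collisions remove there, which is of order $\nu|\mu'(c)|\omega_B/k$ per unit time. Multiplying by $c$ and dividing by the wave energy $a^2$ gives a rate of order $\gamma/\Omega$.

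Near $\Omega=1$ this argument needs two conditions. The layer must adjust faster than the wave decays, so $w\gg\gamma$. The direct friction on the wave, of rate $\nu/2$, must be negligible, so $\nu\ll\gamma$. Up to $\delta$, these conditions give exactly the range of $\nu$ in \eqref{range}.

\subsection{Main idea of the proof}
Inside the layer the nonlinear term is at least as strong as the linear terms, and it acts for exponentially many bounce periods. We therefore make no attempt to approximate $F$ in a norm. We compute only the energy transfer. To do so we test \eqref{VPF} against a function built from the adjoint steady problem, at the actual amplitude and phase of the wave. The transfer then equals the Zakharov-Karpman expression, plus a time derivative, plus errors which \eqref{dee} controls.

Several of the tools are classical. The test function is a corrector in the sense of homogenization \cite{Ev}, and the monotonicity in Theorem \ref{T2} parallels a property of effective diffusivities \cite{AM}. The square root decomposition below comes from the theory of hydrodynamic limits \cite{BGL}. We also use forms of velocity averaging \cite{GLPS} and of hypocoercivity \cite{Vi,DMS}.

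From now on we assume \eqref{range} and set
\[
w=(\nu k^2)^{\f13},\qquad \sigma=\sqrt{\gamma/w},\qquad \eta=\gamma^{\f\delta6},\qquad \ell=\eta^{-\f1{10}}.
\]
The exponent $\kappa$ is taken much smaller than $\delta$. We will constantly use
\begin{equation}\label{scales}
w^2\la\eps\la w^2,\qquad w\le\gamma^{\f13}\le\sigma\la\eta,\qquad \f w\sigma=\f{\sigma w^2}\gamma=\Big(\f{w^3}\gamma\Big)^{\f12}\le\eta .
\end{equation}
We use \eqref{dee} only through the bounds $\sup_t\cH\le\eps^2$ and $\nu\int_0^\infty I\le\eps^2$. Hence every estimate remains valid when the origin of time is shifted.

In Section \ref{S2} we reduce the field to two waves. In Section \ref{S3} we construct the corrector and prove Theorem \ref{T2}. Section \ref{S4} gives an equation for the amplitudes, and Section \ref{S5} evaluates the transfer term in it. Theorem \ref{T1} is proved in Section \ref{S6}. We close the introduction with two preliminary facts.

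\begin{prop}\label{ent}
Let $\cN=(I+2\eps^2)^{1/2}$, and set $\cN_f=\eps$ and $\cN_J=\cN_{\pa_vf}=\cN$. Each $g\in\{f,J,\pa_vf\}$ can be written as $g=\sqrt\mu\,g^1+g^2$, with $\|g^1\|\le2\cN_g$ and $\|g^2\|_{L^1}\le\eps\cN_g$. In particular, for any weight $W(v)$,
\begin{equation}\label{Wg}
\iint|Wg|\,dxdv\le\big(2\|W\sqrt\mu\|_{L^2}+\eps\|W\|_{L^\infty}\big)\cN_g .
\end{equation}
Moreover $E=E^1+E^2$, with $\|E^1\|_{H^1}\la\eps$ and $\|E^2\|_{L^\infty}\la\eps^2$, and
\begin{equation}\label{NR}
\|E\|_{L^\infty}\la\eps,\qquad \|\cN\|_*\la\sqrt{\gamma w}=\f\gamma\sigma,\qquad \big\|\|R\|_{L^1}\big\|_*\la(w^2+\gamma)\eps .
\end{equation}
\end{prop}

\begin{proof}
Let $z=\sqrt F-\sqrt\mu$. Then $\|z\|^2\le\cH\le\eps^2$, and
\[
I=\|2z_v+vz\|^2=4\|z_v\|^2+\|vz\|^2-2\|z\|^2 .
\]
Thus $\|2z_v\|$ and $\|vz\|$ are at most $\cN$. The decompositions are
\[
f=2\sqrt\mu\,z+z^2,\qquad J=(\sqrt\mu+z)(2z_v+vz),\qquad \pa_vf=\sqrt\mu\,(2z_v-vz)+2zz_v .
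\]
The first one gives the decomposition of $E$. Next, $\|\cN\|_*^2\le\gamma\eps^2/\nu+\eps^2\la\gamma w$. Finally $\|R\|_{L^1}\la\nu\cN+\eps^2$, and $w^3\sqrt{\gamma w}\le\gamma w^2$.
\end{proof}

\begin{prop}\label{disp}
For $\xi\in\R$ and $\zeta=\xi+i\gamma$,
\[
|D_n(\zeta)|\ga\gamma^{1/n^2}\quad(n\ge2),\qquad\qquad |D_n(\zeta)|+\gamma\ga\min\{1,|\xi-\omega_n|,|\xi+\omega_n|\}\quad(n=1,2).
\]
\end{prop}

\begin{proof}
We have $D_n(\zeta)=1+(kn)^{-2}Z(\zeta/kn)$, where $Z(u)=\int\f{\mu'(v)}{u-v}dv$ is Lipschitz on the closed upper half plane. Therefore $D_n(\zeta)=D_n(\xi)+\cO(\gamma)$, and it suffices to treat $D_n(\xi)$. On the real axis $\Im Z=\pi u\mu(u)$ and $Z(0)=1$. At infinity $\Re Z=-u^{-2}+O(u^{-4})$, and this expansion can be differentiated. In particular $Z(\R)$ does not meet $(-\infty,0]$, so $|D_n|$ is bounded below whenever $kn$ is.

Now let $kn$ be small, depending on $\kappa$, and suppose that $|D_n(\xi)|\le\kappa/2$. Then $Z(u)$ is small at $u=\xi/kn$, so $|u|$ is large and $\Re D_n=1-\xi^{-2}(1+O(u^{-2}))$. Hence $\big||\xi|-1\big|\le\kappa$, and
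\[
|\Im D_n(\xi)|\ge e^{-(1+\kappa)^2/(2k^2n^2)}\ga\gamma^{1/n^2}.
\]
For $n=1,2$ and $\big||\xi|-1\big|\le\kappa$ we also have $|\pa_\xi\Re D_n|\ge1$, which gives the second bound.
\end{proof}

\section{Estimates of the electric field}\label{S2}
In this section we show that the field has no significant part other than the two fundamental waves.

\subsection{Estimate of the velocity averages}
Call a smooth weight $W(v)$ \emph{admissible} if $|\pa^jW|\la1$ for $0\le j\le4$. Set $\|W\|_\mu=\sup\,(|W|+|W'|)\sqrt\mu$. For $n\ge1$ define
\[
K_n[W](s)=-\int W\mu'e^{-iknvs}dv,\qquad S_n[W](t)=\int Wf_n\,dv-\int_0^tK_n[W](s)E_n(t-s)\,ds .
\]
We have $|K_n[W](s)|\la(1+s)^{-4}$. Hence
\[
\wh{K_n[W]}(\zeta)=\int\f{W\mu'}{i(\zeta-knv)}\,dv
\]
is bounded and Lipschitz on the closed upper half plane, with constants $\cO(1)$. The choice $W=1$ gives the Volterra equation
\begin{equation}\label{Volterra}
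ikn\,D_n\,\wh{E_n}=\wh{S_n[1]} .
\end{equation}

\begin{prop}\label{avg}
If $W$ is admissible, then $\|S_n[W]\|_*\la n\sqrt\gamma\,\big(\|W\|_\mu+\sqrt\gamma\big)\eps$.
\end{prop}

\begin{proof}
Write $\mathcal F_s[g]=\int e^{-iknvs}g\,dv$. Test \eqref{mode} on $0\le t'\le t$ against $\chi(w(t-t'))We^{-iknv(t-t')}$. This gives
\begin{align*}
S_n[W](t)={}&\chi(wt)\mathcal F_t[Wf_n(0)]-\int_0^t\big(1-\chi(ws)\big)K_n[W](s)E_n(t-s)\,ds\\
&+\int_0^t\Big\{-w\chi'(ws)\mathcal F_s[Wf_n]+\chi(ws)\mathcal F_s\big[W(\nu\pa_vJ-E\pa_vf)_n\big]\Big\}(t-s)\,ds .
\end{align*}
For the first term, apply Plancherel's theorem to $f^1$ and the $L^1$ bound to $f^2$. Its $*$-norm is $\cO(\sqrt\gamma\,(\|W\|_\mu+w^{3/2})\eps)$. The second term is $\cO(w^3\eps)$, by the decay of the kernel.

In the last line we integrate by parts in $v$ in the terms containing $\chi'$ and $J$. Recall that $s\le2/w$, and that $s\ge1/w$ where $\chi'(ws)\ne0$. So the integrand is bounded by $\cO(nw^2)$ times a sum of terms $|\mathcal F_s[\wt Wg_n(t-s)]|$, with
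\[
\wt W\in\{W,W'\},\qquad g\in\{f,\ \pa_vf,\ J,\ \eps^{-1}E\pa_vf\}.
\]
Each such $g$ equals $\sqrt\mu\,g^1+g^2$ with $\|g^1\|\la\cN$ and $\|g^2\|_{L^1}\la\eps\cN$. For $g^1$ we use the Cauchy-Schwarz inequality in $s$, then Fubini's theorem, then Plancherel's theorem in $s$. For $g^2$ we use Minkowski's inequality. We obtain
\[
\Big\|\int_0^{\min\{t,2/w\}}\big|\mathcal F_s[\wt Wg_n(t-s)]\big|\,ds\Big\|_*\la\big(w^{-\f12}\|W\|_\mu+w^{-1}\eps\big)\|\cN\|_*\la\sqrt\gamma\,\big(\|W\|_\mu+w^{\f32}\big).
\]
Since $w^2\la\eps$ and $w^3\le\gamma$, the proposition follows.
\end{proof}

\subsection{Reduction to two waves}
\begin{prop}\label{two}
For every admissible $W$,
\[
\Big\|\big\|E-2\Re\big((A_++A_-)e^{ix}\big)\big\|_{L^2_x}\Big\|_*+\Big\|\int Wf_2\,dv\Big\|_*\la\gamma^{\f13}\eps .
\]
\end{prop}

\begin{proof}
By \eqref{Volterra} and Proposition \ref{avg}, uniformly in $n\ge1$,
\begin{equation}\label{DE}
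\Big(\gamma\int_\R\big|D_n\wh{E_n}\big|^2(\xi+i\gamma)\,d\xi\Big)^{\f12}\la\sqrt\gamma\,\eps .
\end{equation}

\est{Estimate of the modes $n\ge3$} Proposition \ref{disp} gives $\|E_n\|_*\la\gamma^{\f12-\f1{n^2}}\eps$. For $n\ge\kappa^{-1/2}$ the right side is $\cO(\sqrt\gamma\,\eps)$. With $n_0=\gamma^{-1/3}$ we find
\[
\sum_{3\le n\le n_0}\|E_n\|_*^2\la\big(\gamma^{\f79}+n_0\gamma\big)\eps^2\la\gamma^{\f23}\eps^2 .
\]
By Proposition \ref{ent}, the modes $n>n_0$ have $L^2_x$ norm $\cO(\eps/n_0+\eps^2)=\cO(\gamma^{1/3}\eps)$.

\est{Estimate of the mode $n=2$} Frequencies $\xi$ at distance at least $\f12$ from $\pm\omega_2$ contribute $\cO(\sqrt\gamma\,\eps)$. We treat $|\xi-\omega_2|\le\f12$; the other interval is handled in the same way. Set
\[
\chi_2=\chi\Big(v-\f{\omega_2}{2k}\Big),\qquad \varphi_2=\f{1-\chi_2}{\omega_2-2kv}.
\]
Then $\|\chi_2\|_\mu\la\gamma^{1/8}$. Note that $S_2[W]=\int W\wt f\,dv$, where $(\pa_t+2ikv)\wt f=\pa_vR_2$ and $\wt f(0)=f_2(0)$. Therefore
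\[
(\pa_t+i\omega_2)S_2[\varphi_2]=iS_2[1]-iS_2[\chi_2]-\int\varphi_2'R_2\,dv,\qquad |S_2[\varphi_2](0)|\la\eps .
\]
We take the Laplace transform of this identity and insert it into \eqref{Volterra}. On the interval considered, $|D_2|\ga|\xi-\omega_2|+\gamma^{1/4}$. So its contribution to $\|E_2\|_*$ is
\[
\cO\Big(\gamma^{-\f14}\big(\|S_2[\chi_2]\|_*+\big\|\|R\|_{L^1}\big\|_*\big)+\|S_2[\varphi_2]\|_*+\gamma^{\f12-\f18}\eps\Big)=\cO\big(\gamma^{\f38}\eps\big),
\]
by Proposition \ref{avg} and \eqref{NR}. Thus $\|E_2\|_*\la\gamma^{3/8}\eps$. Another application of Proposition \ref{avg} gives the bound on $\int Wf_2\,dv$.

\est{Estimate of the mode $n=1$} We have $ik(E_1-A_+-A_-)=\int Wf_1\,dv$, where
\[
W=1-\beta^{-1}\big(\varphi(v)+\varphi(-v)\big).
\]
We claim that $\wh{K_1[W]}(\pm\omega)=\cO(\gamma)$. As $W$ is real and even, it suffices to consider $+\omega$. Inserting a factor $1-\chi(v\pm c)$ in the integral defining $D_1$ changes $D_1$ and $D_1'$ by $\cO(\gamma)$. Hence
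\[
\wh{K_1[1]}(\omega)=ik+\cO(\gamma),\qquad \wh{K_1[\varphi]}(\omega)=ik\beta+\cO(\gamma),\qquad \int\varphi\mu'\,dv=-k+\cO(\gamma).
\]
Partial fractions give
\[
\wh{K_1[\varphi(-\cdot)]}(\omega)=\f1{2i\omega}\int\big(1-\chi(v+c)\big)\mu'\Big(\f1{\omega+i0-kv}+\f1{\omega+kv}\Big)dv=\f{-k+k+\cO(\gamma)}{2i\omega}.
\]
This proves the claim. By the Lipschitz bound and Proposition \ref{disp}, $|\wh{K_1[W]}|\la|D_1|+\gamma$ on the line $\Im\zeta=\gamma$. Now \eqref{DE}, the bound $|E_1|\la\eps$ and Proposition \ref{avg} give $\|E_1-A_+-A_-\|_*\la\sqrt\gamma\,\eps$.
\end{proof}

\section{Estimates of the corrector}\label{S3}
This section does not involve $k$, $\nu$ or $F$. For $\cA\in\mathbb C$ set
\[
\cE_\cA(y)=2\Re(\cA e^{iy}),\qquad b=2|\cA|,\qquad \cL_\cA=p\pa_y+\cE_\cA\pa_p+\pa_p^2 .
\]
Here $O(\cdot)$ allows a constant $C(1+b)^C$, where $C$ depends only on the number of derivatives involved. We drop the index $\cA$ when no confusion can arise.

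\subsection{The steady equation}
\begin{prop}\label{lin}
Let $g\in H^\infty$ satisfy $\av g=\pa_pV_0$ with $V_0\in L^2(\R)$. Then $\cL u=g$ has a unique solution $u\in X$. For every $N$,
\[
\|\nabla u\|_{H^N}=O\big(\|g\|_{H^{N+1}}+\|V_0\|_{L^2}\big),
\]
and with an absolute constant $C$,
\begin{equation}\label{uy}
\|u_y\|\le C(1+b)^{\f12}\big(\|u_p\|+\|\nabla g\|\big).
\end{equation}
If $g=\pa_pV$ with $V\in H^\infty$, then
\begin{equation}\label{energy}
\|u_p\|^2=(V,u_p).
\end{equation}
\end{prop}

\begin{proof}
For $0<\theta\le1$ the operator $\cL^\theta=\cL+\theta(\pa_y^2-1)$ is elliptic and coercive. By the Lions-Lax-Milgram theorem and difference quotients, $\cL^\theta u=g$ has a solution in $H^\infty$. The transport part of $\cL$ is antisymmetric, as one checks with a cutoff in $p$. Set
\[
B(u,u')=(u_p,u_p')+\theta(u_y,u_y')+\theta(u,u').
\]
From $\cL^\theta u_p=g_p-u_y$ and $\cL^\theta u_y=g_y-\cE_yu_p$ we obtain
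\begin{gather*}
B(u_p,u_p)=(u_y-g_p,u_p),\qquad B(u_y,u_y)=(\cE_yu_p-g_y,u_y),\\
\|u_y\|^2=(g_p,u_y)+(g_y-\cE_yu_p,u_p)+2B(u_p,u_y).
\end{gather*}
The Cauchy-Schwarz inequality for $B$ yields \eqref{uy}, and then
\begin{equation}\label{step}
\|u_y\|+\|\nabla u_p\|=O\big(\|u_p\|+\|\nabla g\|\big).
\end{equation}
Also $B(u,u)=-(g,u)\le\|V_0\|_{L^2}\|u_p\|+\|g\|\|u_y\|$. Together these inequalities bound $\nabla u$, $\nabla u_p$ and $\theta^{1/2}u$, uniformly in $\theta$.

Suppose that we have bounded the derivatives of $u$ of orders $1,\dots,N$, and those of order $N+1$ which contain $\pa_p$. Apply \eqref{step} to $\pa_y^Nu$. Every term of the commutator contains $\pa_p$, so we obtain a bound for $\pa_y^{N+1}u$. Next apply \eqref{step} to all derivatives of order $N$. Their commutators involve only derivatives of orders $1,\dots,N$. This advances the induction by one step.

Now subtract the constant $\av u(0)$ and let $\theta\to0$. The limit is a solution in $X$. The three identities above also hold for it, with $\theta=0$, so it satisfies \eqref{uy}.

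To prove \eqref{energy} for any solution in $X$, multiply the equation by $u\chi(p/L)$. We have $\|u\|_{L^2(|p|\le2L)}\le C_uL$, and $\av{\cE u^2}=\av{\cE u_{\neq}(u+\av u)}$. So the terms containing $\chi'$ are bounded by a constant times the $L^2$ norms of $u_p$, $u_{\neq}$ and $V$ on $\{|p|\ge L\}$. These tend to zero. Finally, if $\cL u=0$, then \eqref{energy} gives $u_p=0$, hence $u_y=0$ and $u=0$.
\end{proof}

\begin{prop}\label{corr}
There is a unique $r=r_\cA\in X$ with $\cL_\cA(p+r)=0$. It is continuously differentiable in $\cA$. For $j\ge1$,
\begin{equation}\label{rbounds}
r=O(1),\qquad \nabla^jr=O\Big(\f1{1+|p|}\Big),\qquad |\nabla_\cA r|+|\nabla_\cA r_p|=O\big((1+|p|)^{\f12}\big).
\end{equation}
Moreover $\av{\cE r}=O((1+|p|)^{-2})$, and
\begin{equation}\label{Phi}
\int_\R\av{\cE r}\,dp=\|r_p\|^2=2\pi|\cA|^2G\big(b^{\f32}\big)=:\Phi\big(|\cA|^2\big).
\end{equation}
\end{prop}

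\begin{proof}
The function $\Psi(p)=-\int_0^\infty e^{ips-s^3/3}ds$ belongs to $H^\infty$. It satisfies $\Psi''+ip\Psi=1$ and $\int|\Psi'|^2dp=\pi$. Hence $r^1=-2\Re(\cA e^{iy}\Psi)$ solves $(p\pa_y+\pa_p^2)r^1=-\cE$. We take $r=r^1+u$, where $\cL u=-\pa_p(\cE r^1)$. Uniqueness follows from Proposition \ref{lin}. By \eqref{energy}, $\|u_p\|\le C|\cA|^2$, so
\begin{equation}\label{small}
\big|\|r_p\|-\sqrt{2\pi}\,|\cA|\big|\le C|\cA|^2 .
\end{equation}
Differentiating in the real or imaginary part of $\cA$ produces the source $-\pa_p\pa_\cA(\cE r^1)-(\pa_\cA\cE)u_p$. Its mean is the $p$-derivative of an $L^2$ function, since $u_{\neq}\in L^2$. Proposition \ref{lin}, applied to difference quotients, gives differentiability in $\cA$ and the last bound in \eqref{rbounds}.

By Sobolev embedding, all derivatives of $r$ of positive order are $O(1)$. The equation reads
\begin{equation}\label{pry}
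p\,r_y=-\cE(1+r_p)-r_{pp}.
\end{equation}
So $r_{\neq}$ and its derivatives are $O((1+|p|)^{-1})$. Averaging \eqref{pry} shows that $\av{r_p}+\av{\cE r}$ is constant. The constant is zero, because both terms are in $L^2$. This proves the second bound in \eqref{rbounds}.

Write $\cE=-\phi'$ with $\av\phi=0$. Since $\av{\phi\cE}=0$, \eqref{pry} gives
\[
\av{\cE r}=\av{\phi r_y}=-p^{-1}\av{\phi(\cE r_p+r_{pp})}=O(p^{-2})\qquad(|p|\ge1).
\]
Thus $\av{r_p}$ is integrable and $r=O(1)$. Multiplying \eqref{pry} by $r\chi(p/L)$ and letting $L\to\infty$ gives the first equality in \eqref{Phi}.

For $b>0$, a translation in $y$ reduces us to $\cE=-b\sin y$. In that case
\begin{equation}\label{rescale}
r_\cA(y,p)=b^{\f12}r^\lambda\big(y,b^{-\f12}p\big),\qquad \lambda=b^{-\f32},
\end{equation}
where $r^\lambda$ solves \eqref{layer}. This proves the solvability of \eqref{layer} and the second equality in \eqref{Phi}.
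\end{proof}

\subsection{Proof of Theorem \ref{T2}}
Continuity of $G$ follows from Proposition \ref{corr}, and at $\Omega=0$ from \eqref{small}. If $r_p^\lambda$ vanished identically, then \eqref{layer} would read $p\,r^\lambda_y=\sin y$, which is impossible at $p=0$. So $G>0$. Let $\mathsf T=p\pa_y-\sin y\,\pa_p$. In the variables of \eqref{layer}, identity \eqref{energy} says that
\[
(\mathsf T+\lambda\pa_p^2)u=\pa_pV\quad\Longrightarrow\quad\lambda\|u_p\|^2=(V,u_p).
\]

\est{Monotonicity} Let $\lambda<\lambda'$ and $u=r^{\lambda'}-r^\lambda$. Then $(\mathsf T+\lambda'\pa_p^2)u=-(\lambda'-\lambda)r^\lambda_{pp}$, so $(r_p^\lambda,u_p)=-\f{\lambda'}{\lambda'-\lambda}\|u_p\|^2$. It follows that $\|r_p^{\lambda'}\|\le\|r_p^\lambda\|$. Hence $\Omega G(\Omega)$ is nondecreasing, and so is $\Phi$.

\est{The limit $\lambda\to0$} Let $\se=\f{p^2}2-\cos y$, so that $\mathsf T\se=0$. Choose a smooth function $Q_0$ with $Q_0(\se)=0$ for $\se\le2$ and $Q_0(\se)=\sqrt{2\se}$ for $\se\ge3$. Set $P=\mathrm{sgn}(p)Q_0(\se)$. Then $\mathsf TP=0$ and $P-p\in X$. The function $u=p+r^\lambda-P$ solves $(\mathsf T+\lambda\pa_p^2)u=-\lambda\pa_p(P_p-1)$. Therefore $\|u_p\|^2=-(P_p-1,u_p)$, that is,
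\begin{equation}\label{linear}
\|r_p^\lambda\|^2=(r_p^\lambda,P_p-1).
\end{equation}
In particular $\|u_p\|\le C$. After the rescaling \eqref{rescale} with $b\ge1$, the right side of \eqref{uy} is at most $Cb^{3/4}$, and the left side is $b^{3/4}\|u_y\|$. So $\|u_y\|\le C$ as well.

Along a subsequence, $p+r^\lambda$ converges weakly in $H^1_{loc}$ to a function $q^0$, with $\mathsf Tq^0=0$ and $q^0_p-1\in L^2$. By uniqueness $r^\lambda$ is odd under $(y,p)\mapsto(-y,-p)$, and so is $q^0$. Since $q^0$ is constant on almost every orbit, it vanishes for $\se<1$ and equals $\mathrm{sgn}(p)Q(\se)$ for $\se>1$. Continuity in $p$ gives $Q(1+)=0$.

Test the equation for $p+r^\lambda$ against $\psi(\se)\mathbf 1_{p>0}$, with $\psi\in C_c^\infty(1,\infty)$. The transport term vanishes. Dividing by $\lambda$ and passing to the limit, we get $\int Q'\psi'\,\Pi\,d\se=0$. So $Q'\Pi$ is constant, and the constant is $1$ because $q_p^0-1\in L^2$. Thus $Q(L)=\int_1^L\Pi^{-1}d\se$.

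On $\{\se<L\}$, the integrals of $q_p^0P_p$, $q_p^0$, $P_p$ and $1$ are $2Q_0(L)$, $2Q(L)$, $2Q_0(L)$ and $2\Pi(L)$. Passing to the limit in \eqref{linear} gives
\[
\lim_{\lambda\to0}\|r_p^\lambda\|^2=(q_p^0-1,P_p-1)=2\lim_{L\to\infty}\big(\Pi(L)-Q(L)\big).
\]
In view of \eqref{defG}, this proves Theorem \ref{T2}. \qed

\smallskip
We record a consequence. Since $\Omega G(\Omega)$ is positive and nondecreasing and $G(0)=1$,
\begin{equation}\label{lower}
\Phi(\sY)\ge C^{-1}\,\sY\,(1+\sY)^{-\f34}\qquad(\sY\ge0).
\end{equation}

\section{Wave amplitude estimate}\label{S4}
We now move the cutoff in \eqref{Apm} close to the resonance. Set
\[
\wt\chi(v)=\chi\Big(\f{kv-\omega}{\ell w}\Big),\qquad \wt\varphi=\f{1-\wt\chi}{\omega-kv},\qquad \wt A_\pm=\f1{ik\beta}\int\wt\varphi(\pm v)f_1\,dv .
\]
The difference $\varphi^\flat=\wt\varphi-\varphi$ is supported in $\{\ell w/k\le|v-c|\le2\}$, where $\mu\la\gamma$. Hence, for $j=0,1$,
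\begin{equation}\label{flat}
\|\sqrt\mu\,\pa_v^j\varphi^\flat\|_{L^2}\la\sigma\ell^{-\f12}w^{-j},\qquad \|\pa_v^j\varphi^\flat\|_{L^\infty}\la w^{-1-j}.
\end{equation}
By \eqref{Wg} and \eqref{scales},
\begin{equation}\label{AA}
|\wt A_\pm-A_\pm|\la\sigma\eps,\qquad |\wt A_\pm|\la\eps .
\end{equation}
Write $E=E_++E_-+E'$, where $E_\pm=2\Re(\wt A_\pm e^{ix})$. Then
\begin{equation}\label{Eprime}
\big\|\|E'\|_{L^2_x}\big\|_*\la\sigma\eps,\qquad \big\|\|E'\|_{L^\infty_x}\big\|_*\la\sigma^{\f12}\eps .
\end{equation}
The first bound follows from Proposition \ref{two} and \eqref{AA}. For the second, apply the inequality $\|g\|_{L^\infty}^2\le C\|g\|_{L^2}\|g\|_{H^1}$ to $g=E'-E^2$, with $E^2$ as in Proposition \ref{ent}.

\begin{prop}\label{amp}
Let $M=\int\varphi'f_0\,dv$, which is real. Then
\begin{equation}\label{ampeq}
\pa_t\wt A_++i\omega\wt A_+=-\f1{k\beta}\int\wt\chi f_1\,dv-\f{iM}{k\beta}\big(\wt A_++\wt A_-\big)+\mathscr R,
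\end{equation}
where
\[
\|\mathscr R\|_*\la\gamma\eps\ell^{-\f12},\qquad |M|\la\eps,\qquad \|\pa_tM\|_*\la(w^2+\gamma)\eps .
\]
\end{prop}

\begin{proof}
The bounds on $M$ follow from \eqref{Wg}, \eqref{NR} and $\pa_tM=-\int\varphi''R_0\,dv$. Testing \eqref{mode} against $\wt\varphi$ gives
\[
ik\beta(\pa_t+i\omega)\wt A_+=-i\int\wt\chi f_1\,dv+\mathscr R_1+\mathscr R_2+\mathscr R_3+\int\varphi'(Ef)_1\,dv,
\]
where
\[
\mathscr R_1=-\Big(k+\int\wt\varphi\mu'dv\Big)E_1,\qquad \mathscr R_2=-\nu\int\wt\varphi'J_1\,dv,\qquad \mathscr R_3=-\int\varphi^\flat(E\pa_vf)_1\,dv .
\]

\est{Estimate of $\mathscr R_1$} Since $\Re D_1(\omega)=0$, the bracket equals $-\mathrm{p.v.}\int\f{\wt\chi\mu'}{\omega-kv}dv$. The function $\wt\chi$ is even about $c$, so this is $\cO(\gamma\ell w)$. Hence $|\mathscr R_1|\la\gamma\eps\eta$.

\est{Estimate of $\mathscr R_2$ and $\mathscr R_3$} By \eqref{Wg}, \eqref{NR} and \eqref{flat},
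\[
\|\mathscr R_2\|_*+\|\mathscr R_3\|_*\la\Big[w^3\Big(1+\f\sigma{w\ell^{1/2}}\Big)+\eps\Big(\f\sigma{\ell^{1/2}}+w\Big)\Big]\f\gamma\sigma\la\gamma\eps\Big(\ell^{-\f12}+\f w\sigma\Big).
\]

\est{Estimate of the nonresonant quadratic term} We have
\[
\int\varphi'(Ef)_1\,dv=(\wt A_++\wt A_-)M+\overline{(\wt A_++\wt A_-)}\int\varphi'f_2\,dv+\int\varphi'(E'f)_1\,dv .
\]
The first term is kept in \eqref{ampeq}. The last one is $\cO(\eps\|E'\|_{L^2}+\eps^2\|E'\|_{L^\infty})$, by Proposition \ref{ent}. Using Proposition \ref{two} and \eqref{Eprime}, we see that the last two terms have $*$-norm $\cO(\sigma\eps^2)$. By \eqref{scales}, this is $\cO(\gamma\eps\eta)$.
\end{proof}

\section{Resonant layer estimate}\label{S5}
We pass to the variables of the layer:
\[
s=wt,\qquad y=x-\omega t,\qquad p=\f{kv-\omega}w,\qquad f=\f wk\mu'(c)\,h,\qquad J=\mu'(c)\cJ,\qquad E=\f{w^2}k\cE .
\]
Set $\sm(p)=\mu'(v)/\mu'(c)$. Since $w^3=\nu k^2$, the equation becomes
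\begin{equation}\label{heq}
\pa_sh+p\pa_yh+\cE(\sm+h_p)=\pa_p\cJ,\qquad \cJ=h_p+\f wkv\,h .
\end{equation}
Note that $\gamma t=\sigma^2s$. Define $\cA_\pm=kw^{-2}e^{\pm i\omega t}\wt A_\pm$. Then $\cE=\cE_++\cE_-+\cE'$, where $\cE'=kw^{-2}E'$ and
\[
\cE_+=2\Re\big(\cA_+e^{iy}\big),\qquad \cE_-=2\Re\big(\cA_-e^{iy}e^{2i\omega s/w}\big).
\]
We have $|\cA_\pm|+\|\cE\|_{L^\infty}\la1$. In this section, integrals and Fourier coefficients are taken in the variables $(y,p)$. The quantity to be computed is the transfer
\[
\mathscr T=\iint\chi(p/\ell)\,\cE_+h\,dydp .
\]

\subsection{Estimate of the distribution in the layer}
Let $B_L=\T\times[-L,L]$ with $1\le L\le3\ell$. On $B_L$ we have $\sm=1+\cO(\ell w)$. Apply \eqref{Wg} to the indicator function of the corresponding velocity interval. Its right side is $\cO(\sqrt{\gamma wL}\,\cN_g)$, because $\eps\la\sqrt{\gamma w}$. This gives
\begin{equation}\label{hb}
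\sup_s\|h\|_{L^1(B_L)}\la\f{L^{1/2}}\sigma,\qquad \big\|\|h_p\|_{L^1(B_L)}+\|\cJ\|_{L^1(B_L)}\big\|_*\la L^{\f12},
\end{equation}
and hence
\begin{equation}\label{drag}
\sup_s\|\cJ-h_p\|_{L^1(B_L)}\la\eta L^{\f12}.
\end{equation}
The bound on $h$ in \eqref{hb} is large. The next proposition improves it for test functions of mean zero.

\begin{prop}\label{test}
Let $\psi(s,y,p)$ be supported in $B_{3\ell}$ and satisfy $\iint\psi\,dydp=0$. If $|\pa_y^j\psi|\le1$ for $0\le j\le2$, then
\[
\Big\|\iint\psi h\,dydp\Big\|_*\la\ell^{\f32}.
\]
\end{prop}

\begin{proof}
Let $\varpi\ge0$ be smooth, even and supported in $[-1,1]$, with $\int\varpi\,dp=1$. Put $c_2=\int p^2\varpi\,dp>0$. For $n\ne0$ set
\[
U_j=\int p^j\varpi h_n\,dp,\qquad \mathfrak n=1+\|h_p\|_{L^1(B_1)}+\|\cJ\|_{L^1(B_1)} .
\]
By Poincar\'e's inequality, $|U_1|+|U_2-c_2U_0|\le C\mathfrak n$. By \eqref{heq}, $\pa_sU_j+inU_{j+1}=\cO(\mathfrak n)$ for $j=0,1$. Therefore
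\[
c_2|U_0|^2+\f1n\pa_s\Im\big(\overline{U_0}U_1\big)=\cO\big(\mathfrak n|U_0|+\mathfrak n^2\big).
\]
Multiply by $\sigma^2e^{-2\sigma^2s}$ and integrate in $s$. By \eqref{hb} we have $\|\mathfrak n\|_*\la1$ and $\sigma^2\sup_s|U_0U_1|\la1$. Hence $\|U_0\|_*\la1$, uniformly in $n\ne0$.

Let $\bar h(s,y)=\int\varpi h\,dp$. Poincar\'e's inequality gives $\iint|\psi||h-\bar h|\le6\ell\|h_p\|_{L^1(B_{3\ell})}$, whose $*$-norm is $\cO(\ell^{3/2})$. Since $\psi$ has mean zero,
\[
\iint\psi\bar h=\sum_{n\ne0}\bar h_n\int\psi_{-n}\,dp,\qquad \Big|\int\psi_{-n}\,dp\Big|\le\f{C\ell}{n^2}.
\]
The $*$-norm of this sum is $\cO(\ell)$.
\end{proof}

Taking $\psi=\chi(p/\ell)e^{-iy}$ gives $\|\int\wt\chi f_1\,dv\|_*\la\gamma w^2\ell^{3/2}$. Together with \eqref{ampeq} and its mirror image for $\wt A_-$, this shows that the amplitudes vary slowly:
\begin{equation}\label{slow}
\|\pa_s\cA_\pm\|_*\la\sigma^2\ell^{\f32}+w\la1 .
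\end{equation}

\subsection{Estimate of the energy transfer}
\begin{prop}\label{transfer}
For $0\le s_1\le\sigma^{-2}$,
\[
\Big|\sigma^2\int_0^{s_1}\Big(\mathscr T+\Phi\big(|\cA_+|^2\big)\Big)ds\Big|\la\ell^{-\f12}.
\]
\end{prop}

\begin{proof}
Let $r=r_{\cA_+(s)}$, $q=p+r$ and $\cL=\cL_{\cA_+(s)}$. Since $|\cA_+|\la1$, all constants in Proposition \ref{corr} are $\cO(1)$. In particular $|r|\le\ell/4$, as $\kappa\ll\delta$. Our test function is
\[
\Theta=\Lambda(p)-\Lambda(q),\qquad \Lambda(p)=\int_0^p\chi(p'/\ell)\,dp' .
\]
It is supported in $B_{3\ell}$. By \eqref{rbounds}, $\Theta$ and its $(y,p)$-derivatives up to order three are $\cO(1)$, and
\begin{equation}\label{Thetas}
|\pa_s\Theta|+|\pa_s\Theta_p|\la\ell^{\f12}|\pa_s\cA_+| .
\end{equation}
Because $\cL q=0$,
\begin{equation}\label{LTheta}
\cL\Theta=\chi(p/\ell)\cE_+-\Xi,\qquad \Xi=\Lambda''(q)q_p^2-\Lambda''(p).
\end{equation}
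Testing \eqref{heq} against $\Theta$ gives the exact identity $\mathscr T=\mathscr T_0+\dots+\mathscr T_6$, where
\begin{gather*}
\mathscr T_0=\iint\Theta\cE_+\sm,\qquad \mathscr T_1=\iint\Xi h,\qquad \mathscr T_2=\f d{ds}\iint\Theta h,\qquad \mathscr T_3=-\iint(\pa_s\Theta)h,\\
\mathscr T_4=\iint\Theta_p(\cJ-h_p),\qquad \mathscr T_5=\iint\cE'\Theta(\sm+h_p),\qquad \mathscr T_6=\iint\cE_-\Theta(\sm+h_p).
\end{gather*}
We write $[\mathscr T_j]=\big|\sigma^2\int_0^{s_1}\mathscr T_j\,ds\big|$.

\est{Estimate of $\mathscr T_0$} Replacing $\sm$ by $1$ costs $\cO(\ell^2w)$. Taylor's formula gives
\[
\Theta=-\chi(p/\ell)r-\Theta^{(2)},\qquad \Theta^{(2)}=r^2\int_0^1(1-\theta)\Lambda''(p+\theta r)\,d\theta .
\]
The remainder is supported in $\{\ell/2\le|p|\le3\ell\}$. There $r_y=\cO(\ell^{-1})$, so $\pa_y\Theta^{(2)}=\cO(\ell^{-2})$. As $\av{\cE_+}=0$, we get $\iint\Theta^{(2)}\cE_+=\cO(\ell^{-1})$. By \eqref{Phi} and the decay of $\av{\cE_+r}$,
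\[
\mathscr T_0=-\Phi\big(|\cA_+|^2\big)+\cO\big(\ell^{-1}+\ell^2w\big).
\]

\est{Estimate of $\mathscr T_1$} The function $\Xi$ is supported in $\{\ell/2\le|p|\le3\ell\}$. By \eqref{rbounds}, $\pa_y^j\Xi=\cO(\ell^{-2})$ for $0\le j\le2$. Both $\cL\Theta$ and $\chi(p/\ell)\cE_+$ have integral zero, so \eqref{LTheta} gives $\iint\Xi=0$. Proposition \ref{test} yields $[\mathscr T_1]\la\ell^{-1/2}$.

\est{Estimate of $\mathscr T_2,\dots,\mathscr T_5$} By \eqref{hb} and \eqref{drag},
\[
[\mathscr T_2]\la\sigma\ell^{\f12},\qquad [\mathscr T_4]\la\eta\ell^{\f12}.
\]
By \eqref{Thetas}, \eqref{slow} and \eqref{hb},
\[
[\mathscr T_3]\la\big(\sigma^2\ell^{\f32}+w\big)\f\ell\sigma\la\eta\ell^{\f52}.
\]
By \eqref{Eprime}, \eqref{hb} and the Cauchy-Schwarz inequality in time, $[\mathscr T_5]\la\sigma^{1/2}\ell$.

\est{Estimate of $\mathscr T_6$} The second wave is not small, but it oscillates rapidly in this frame. We have
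\[
\mathscr T_6=2\Re\big(e^{2i\omega s/w}\cA_-U\big),\qquad U=\iint e^{iy}\big(\Theta\sm-\Theta_ph\big).
\]
To compute $\pa_sU$, test \eqref{heq} against $e^{iy}\Theta_p$ and move all derivatives of $h$ onto the test function. By \eqref{hb}, \eqref{drag}, \eqref{slow} and \eqref{Thetas},
\[
\sup_s|U|+\|\pa_sU\|_*\la\ell^{\f32}\sigma^{-1}.
\]
An integration by parts in $s$ gains a factor $w$. Hence $[\mathscr T_6]\la w\ell^{3/2}\sigma^{-1}\le\eta\ell^{3/2}$.

\smallskip
Since $w\le\sigma\la\eta=\ell^{-10}$, every error above is $\cO(\ell^{-1/2})$.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S6}
Part (1) follows from Proposition \ref{two}, after a shift in time, when $\kappa$ is small. By symmetry it suffices to prove part (2) for $A_+$.

\smallskip
\underline{\emph{Step 1: Energy balance on one Landau time.}} Set $\sY=|\cA_+|^2$. Multiply \eqref{ampeq} by $2k^2w^{-4}\overline{\wt A_+}$ and take the real part. The term $-iM\wt A_+/k\beta$ drops out, because $M$ is real. Next,
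\[
2\Re\Big(\overline{\wt A_+}\int\wt\chi f_1\,dv\Big)=\iint\wt\chi E_+f\,dxdv=\f{w^4}{k^3}\mu'(c)\,\mathscr T .
\]
By the definition of $\gamma$, we obtain
\[
\f{d\sY}{dt}=\f\gamma\pi\mathscr T+\f{2M}{k\beta}\Im\big(e^{2i\omega t}\cA_-\overline{\cA_+}\big)+\cO\big(w^{-2}|\mathscr R|\big).
\]
Integrate over $[0,t]$ with $t\le1/\gamma$. The last term contributes $\cO(\ell^{-1/2})$. In the middle term we integrate by parts in time. By Proposition \ref{amp} and \eqref{slow}, it contributes
\[
\cO\Big(\eps+\f{(w^2+\gamma)\eps}\gamma+\f{\eps w}\gamma\Big)=\cO(\eta).
\]
The first term is given by Proposition \ref{transfer}. Shifting the origin of time, we find a number $\mathsf d$ with $\ell^{-1/2}\le\mathsf d\la\ell^{-1/2}$ such that
\begin{equation}\label{balance}
\Big|\sY(t_2)-\sY(t_1)+\f\gamma\pi\int_{t_1}^{t_2}\Phi(\sY)\,dt\Big|\le\mathsf d\qquad\text{whenever }0\le t_1\le t_2\le t_1+\f1\gamma .
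\end{equation}

\underline{\emph{Step 2: Comparison for all times.}} Let $\bar\sY=(kw^{-2}a_+)^2$. By \eqref{Phi}, equation \eqref{ODE} reads
\[
\f{d\bar\sY}{dt}=-\f\gamma\pi\Phi(\bar\sY).
\]
It has a unique global solution, since $\Phi$ is continuous and nondecreasing with $\Phi(0)=0$. By \eqref{AA} we may assume that $|\sY(0)-\bar\sY(0)|\le\mathsf d$.

Fix $t$, and consider the longest interval ending at $t$ on which $\sY-\bar\sY$ keeps its sign. On this interval $\Phi(\sY)-\Phi(\bar\sY)$ has the same sign or vanishes. Summing \eqref{balance} over it gives
\begin{equation}\label{short}
|\sY(t)-\bar\sY(t)|\le(2+\gamma t)\,\mathsf d .
\end{equation}

For large times we use the decay of both functions. We have $\sY,\bar\sY\la1$. By \eqref{lower}, there is $\alpha_0\in(0,1]$ with $\alpha_0\ga1$ such that $\Phi(\sY)\ge\pi\alpha_0\sY$ and $\Phi(\bar\sY)\ge\pi\alpha_0\bar\sY$. By \eqref{balance}, $\sY(t')\ge\sY(t+1/\gamma)-\mathsf d$ for $t'\in[t,t+1/\gamma]$. A second use of \eqref{balance} gives
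\[
(1+\alpha_0)\,\sY(t+1/\gamma)\le\sY(t)+2\mathsf d .
\]
Iterating,
\[
\sY(t)\le(1+\alpha_0)^{-\lfloor\gamma t\rfloor}\sup\sY+\f{2\mathsf d}{\alpha_0},
\]
and the same bound holds for $\bar\sY$. So both functions are $\cO(\mathsf d)$ when $\gamma t\ge\alpha_0^{-1}\gamma^{-\kappa}$. For smaller $t$ we use \eqref{short}. Altogether,
\[
\sup_{t\ge0}|\sY-\bar\sY|\la\ell^{-\f12}=\gamma^{\f\delta{120}}.
\]
Taking square roots and using \eqref{AA}, we conclude that
\[
\sup_{t\ge0}\big||A_+|-a_+\big|\le\gamma^{\f\delta{240}-C\kappa}\eps
\]
with an absolute constant $C$. Choosing $\kappa$ to be a sufficiently small multiple of $\delta$ completes the proof. \qed

\begin{proof}[Proof of Corollary \ref{C1}]
By Theorem \ref{T1}, it suffices to prove the statements for $a_+$. If $\Omega_0\to0$, then $G(\Omega(a_+(t)))=1+o(1)$ uniformly in $t$, which gives (1).

In general, $\Omega=\Omega(a_+(t))$ solves $\dot\Omega=-\f32\gamma\,\Omega G(\Omega)$. Suppose that $\Omega_0\to\infty$. By Theorem \ref{T2}, $\dot\Omega=-\f32\gamma C_*(1+o(1))$ as long as $\Omega\ge\Omega_0^{1/2}$. Afterwards $\Omega$ keeps decreasing. Hence $\Omega/\Omega_0=(1-t/T_*)_++o(1)$ uniformly in $t$. Since $a_+/a_0=(\Omega/\Omega_0)^{2/3}$, this gives (2).
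\end{proof}

\begin{thebibliography}{99}

\bibitem{Au} S. P. Auerbach, Collisional damping of Langmuir waves in the collisionless limit, Phys. Fluids 20 (1977).

\bibitem{AM} M. Avellaneda and A. Majda, An integral representation and bounds on the effective diffusivity in passive advection by laminar and turbulent flows, Comm. Math. Phys. 138 (1991).

\bibitem{BGL} C. Bardos, F. Golse and C. D. Levermore, Fluid dynamic limits of kinetic equations II, Comm. Pure Appl. Math. 46 (1993).

\bibitem{Bj} J. Bedrossian, Suppression of plasma echoes and Landau damping in Sobolev spaces by weak collisions in a Vlasov-Fokker-Planck equation, Ann. PDE 3 (2017), Paper No. 19.

\bibitem{BMM} J. Bedrossian, N. Masmoudi and C. Mouhot, Landau damping: paraproducts and Gevrey regularity, Ann. PDE 2 (2016).

\bibitem{BZZ} J. Bedrossian, W. Zhao and R. Zi, Landau damping, collisionless limit, and stability threshold for the Vlasov-Poisson equation with nonlinear Fokker-Planck collisions, Comm. Math. Phys. 406 (2025), Paper No. 166.

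\bibitem{BZZ2} J. Bedrossian, W. Zhao and R. Zi, Landau damping and the long-time collisionless limit of the Vlasov-Poisson-Landau equation, arXiv:2508.17420.

\bibitem{BB} H. L. Berk and B. N. Breizman, Saturation of a single mode driven by an energetic injected beam. I. Plasma wave problem, Phys. Fluids B 2 (1990).

\bibitem{CLN} S. Chaturvedi, J. Luk and T. T. Nguyen, The Vlasov-Poisson-Landau system in the weakly collisional regime, J. Amer. Math. Soc. 36 (2023), 1103--1189.

\bibitem{CJ} J. D. Crawford and A. Jayaraman, First principles justification of a ``single wave model'' for electrostatic instabilities, arXiv:physics/9804014.

\bibitem{De} P. Degond, Global existence of smooth solutions for the Vlasov-Fokker-Planck equation in 1 and 2 space dimensions, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).

\bibitem{DMS} J. Dolbeault, C. Mouhot and C. Schmeiser, Hypocoercivity for linear kinetic equations conserving mass, Trans. Amer. Math. Soc. 367 (2015).

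\bibitem{Ev} L. C. Evans, The perturbed test function method for viscosity solutions of nonlinear PDE, Proc. Roy. Soc. Edinburgh Sect. A 111 (1989).

\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, Regularity of the moments of the solution of a transport equation, J. Funct. Anal. 76 (1988).

\bibitem{Ha} R. Haberman, Critical layers in parallel flows, Stud. Appl. Math. 51 (1972).

\bibitem{IPWW} A. D. Ionescu, B. Pausader, X. Wang and K. Widmayer, Nonlinear Landau damping and wave operators in sharp Gevrey spaces, preprint (2024).

\bibitem{JT} A. S. Joglekar and A. G. R. Thomas, On the evolution of a large-amplitude, weakly-collisional electron plasma wave, arXiv:2603.11225.

\bibitem{La} L. D. Landau, On the vibrations of the electronic plasma, J. Phys. (USSR) 10 (1946).

\bibitem{L1} Y. Luo, Weak collision effect on nonlinear Landau damping for the Vlasov-Poisson-Fokker-Planck system, arXiv:2401.05601.

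\bibitem{L2} Y. Luo, Eventual collisional relaxation after large echo-driven amplification in a weakly collisional Vlasov-Poisson-Fokker-Planck system, arXiv:2611.16761.

\bibitem{MV} C. Mouhot and C. Villani, On Landau damping, Acta Math. 207 (2011).

\bibitem{ON} T. O'Neil, Collisionless damping of nonlinear plasma oscillations, Phys. Fluids 8 (1965).

\bibitem{Vi} C. Villani, Hypocoercivity, Mem. Amer. Math. Soc. 202 (2009).

\bibitem{ZK} V. E. Zakharov and V. I. Karpman, On the nonlinear theory of the damping of plasma waves, Soviet Phys. JETP 16 (1963).

\bibitem{ZZ1} W. Zhao and R. Zi, Optimal stability threshold in lower regularity spaces for the Vlasov-Poisson-Fokker-Planck equations, arXiv:2603.29204.

\bibitem{ZZ2} W. Zhao and R. Zi, Stability of plasma echo growth and the sharp Sobolev stability threshold for the Vlasov-Poisson-Landau equation, arXiv:2611.20080.

\end{thebibliography}

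\end{document}
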